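# The Rasmussen invariants of all characteristics are linearly independent

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all possible joint values of the Rasmussen invariants $s_0,s_2,s_3,s_5,\dots$ of a knot. Every sequence of even integers with $s_p=s_0$ for almost all primes $p$ occurs, even for a topologically slice knot. This proves a conjecture of Schütz, answers a question of Lipshitz and Sarkar, and gives infinitely many linearly independent slice-torus invariants. The same construction shows that the Khovanov homology of knots contains torsion of every order.

## 1. Introduction

A *slice-torus invariant* is a homomorphism from the smooth concordance group $\mathcal C$ to $\mathbb R$ that is bounded by the slice genus and equals it on positive torus knots [Li, Le]. Examples are the Ozsváth–Szabó invariant $\tau$, the Seiberg–Witten invariant $q_M$ [IT], and half the Rasmussen invariant [Ra] over any field. The Rasmussen invariant depends only on the characteristic $c$ of the field, and we denote it by $s_c$.

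How many independent slice-torus invariants are there? Hedden and Ording [HO] separated $\tau$ from $s_0/2$. Lewark [Le] showed that these two and any one $\mathfrak{sl}_N$ invariant, $N\ge3$, are independent. Iida, Sano, Sato and Taniguchi [ISST] separated $q_M$ from many other examples. In particular they showed that
$$q_M(9_{42})=-1,\qquad s_c(9_{42})=0\ \text{ for all }c. \tag{1}$$

Among the Rasmussen invariants, Seed found a knot with $s_2\ne s_0$ (see [LS14]), and Lewark and Zibrowius found one with $s_3\neq s_0$. See [LZ, Sch] for these and further calculations. To our knowledge, all previous examples come from computer calculations and concern a few small primes.

Lipshitz and Sarkar [LS14, Question 6.2] asked about the image of $(s_0,s_2,s_3,\dots)$ on $\mathcal C$ and on its subgroup of topologically slice knots. Schütz [Sch] proved that every knot has $s_p=s_0$ for all but finitely many $p$. He conjectured [Sch, Conjecture 1.3] that
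$$\big((s_0-s_p)/2\big)_p:\ \mathcal C\longrightarrow\bigoplus_{p\text{ prime}}\mathbb Z$$
is surjective. We answer the question and prove the conjecture.

**Theorem A.** *For every $n\ge2$ there is a knot $K_n$ with*
$$s_c(K_n)=\begin{cases}2n-4&\text{if $c$ is an odd prime dividing $n$,}\\ 2n-2&\text{otherwise.}\end{cases}$$
*There is also a knot $K_*$ with $s_2(K_*)=2$ and $s_c(K_*)=0$ for all $c\ne2$.*

**Theorem B.** *A sequence $(a_0,a_2,a_3,a_5,\dots)$ of even integers equals $(s_c(K))_c$ for some knot $K$ if and only if $a_p=a_0$ for all but finitely many $p$. The knot can be chosen topologically slice, and with any prescribed integer value of $q_M$.*

Thus $q_M,s_0,s_2,s_3,\dots$ are linearly independent, even on topologically slice knots. All slice-torus invariants agree on the subgroup of squeezed knots, which contains all alternating and quasipositive knots [FLL]. So the quotient of $\mathcal C$ by this subgroup has a $\mathbb Z^\infty$ summand generated by topologically slice knots.

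The knots $K_n$ also settle which orders of torsion occur in Khovanov homology. Bar-Natan [BN07] found torsion of orders $3$, $5$ and $7$ by computer. Mukherjee and Schütz [MS] constructed links with torsion of order $p^k$ for $p\in\{3,5,7\}$ and all $k$. We know of no earlier result covering infinitely many primes.

**Theorem C.** *For every $n\geq 2$, the group $Kh^{0,2n-5}(K_n;\mathbb Z)$ contains an element of order $n$.*

**Outline.** We treat the Bar-Natan complex of a link as a module over a ring with one variable $x_v$ for each component. Joining two components by a highly twisted band approximates a derived tensor product or a derived Hom, according to the sign of the twisting (§3).

In §4 we construct a link whose eight components are indexed by the vertices of a cube. For our purposes its complex can be replaced by an explicit ring, in which $x_v$ is an affine function of $v$. The alternating sum of a quadratic function over the vertices of a cube is zero. This gives a linear relation among the quadrics $x_v^2-hx_v$.

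In §5 we show that the Rasmussen invariant of a band sum of cube links detects whether a matrix formed from these relations has full rank. In §6 we take that matrix to be the Laplacian of an $n$-cycle.

Several ingredients have precedents. The module structure is studied in [HN, LS22], and bimodules were used to produce torsion in [MS]. Our treatment of many full twists follows ideas of Rozansky [Ro], developed in [Wi, MMSW]. The resolutions in §3 are Tate's [Ta]. We use no computer calculations, except that the clause about $q_M$ relies on (1).

## 2. Bar-Natan complexes as modules

### Conventions

Let $\Lambda=\mathbb Z[h]$. We use the Frobenius algebra $\Lambda[X]/(X^2-hX)$ with
$$\Delta(1)=X\otimes1+1\otimes X-h\,(1\otimes 1),\qquad \Delta(X)=X\otimes X.$$
Multiplication by $h$ or $X$ has quantum degree $-2$, and $\{j\}$ raises quantum degrees by $j$. Links are oriented. We write $C(L)$ for the complex of a diagram of $L$, and $H^*(L)$ for its homology. Khovanov homology is the homology of $C(L)/h$. For the $m$-component unlink, $1^{\otimes m}$ has quantum degree $m$.

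We also use Bar-Natan's tangle complexes $[\![T]\!]$, in the dotted cobordism category of this Frobenius algebra [BN05, BN07]. For tangles with the same $2k$ oriented endpoints,
$$\operatorname{Hom}([\![T]\!],[\![T']\!])\simeq C(\overline T\cup T')\{-k\}, \tag{2}$$
where $\overline T$ is the reversed mirror image. A cobordism $\Sigma$ between such tangles induces a map of quantum degree $\chi(\Sigma)-k$.

A *marked link* has marked points $p_v$, indexed by a finite set $I$, with at least one on each component. Put
$$R=\Lambda[x_v:v\in I]/(x_v^2-hx_v),$$
with $1$ in quantum degree $0$. Colour a diagram in checkerboard fashion, with the unbounded region white. Let $x_v$ act on $C(L)$ by the dot operator $X_{p_v}$ if the region to the left of $p_v$ is black, and by $h-X_{p_v}$ otherwise.

For an ordered pair $e=(v,w)$ of distinct indices, set
$$U_e=x_v-x_w,\qquad V_e=x_v+x_w-h.$$
As polynomials,
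$$U_eV_e=(x_v^2-hx_v)-(x_w^2-hx_w). \tag{3}$$
So the defining relation for $x_w$ can be replaced by $U_eV_e=0$. Both factors are, up to sign, monic and linear in $x_w$. Hence in $R$
$$\operatorname{Ann}(U_e)=(V_e),\qquad \operatorname{Ann}(V_e)=(U_e). \tag{4}$$

Let $\mathcal D(R)$ be the derived category of graded $R$-modules. The following is the version we need of an invariance result in [HN, LS22].

**Lemma 2.1.** *The isomorphism class of $C(L)$ in $\mathcal D(R)$ is an isotopy invariant of the marked link.*

*Proof.* Reidemeister moves away from the marked points give $R$-linear homotopy equivalences. It remains to move a marked point $p$ past a crossing to a point $p'$.

Let $x,x'$ be the corresponding operators, and let $R'$ be the ring with both variables. Put $U=x-x'$ and $V=x+x'-h$. The colour on the left changes at the crossing, so
$$U=\pm(X_p+X_{p'}-h),\qquad V=\pm(X_p-X_{p'}).$$
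Write $C(L)$ as the cone of the saddle at this crossing, and let $\eta$ be the reverse saddle. It is $R'$-linear, with $\eta^2=0$ and $V\eta=0$. Neck cutting gives $d\eta+\eta d=U$, after choosing the sign of $\eta$.

Thus $C(L)$ is a dg module over the dg algebra
$$\mathcal T=R'\oplus(R'/V)\eta,\qquad d\eta=U,\quad \eta^2=0.$$
By (4), the projection $\mathcal T\to R'/U=R$ is a quasi-isomorphism. So $C(L)$ is isomorphic in $\mathcal D(\mathcal T)$ to the pullback of some $M\in\mathcal D(R)$. The two inclusions $R\to\mathcal T$, using $x$ or $x'$, are both sections of the projection. Hence both restrictions of $C(L)$ are isomorphic to $M$. ∎

### Lee classes

We recall the standard facts of Lee theory [Lee, BM, Ra]; see also [Sch, §2]. The module $h^{-1}H^*(L)$ is free over $\mathbb Z[h^{\pm1}]$, with a homogeneous generator $\alpha_J$ for each sublink $J\subset L$. The generator $\alpha_J$ has homological degree $2\operatorname{lk}(J,L\setminus J)$. The operator $x_v$ acts on it by $h$ if $p_v\in J$, and by $0$ otherwise.

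For an $R$-module $M$, put
$$M_o=M[h^{-1}]/(x_v:v\in I).$$
This functor is exact, because $R_o=\mathbb Z[h^{\pm1}]$ is a direct factor of $R[h^{-1}]$. A morphism $M\to M'$ in $\mathcal D(R)$ is *local* if it induces an isomorphism $H^*(M_o)\to H^*(M'_o)$. An oriented cobordism without closed components, which is a product near the marked points, induces a local map.

Suppose $H^*(M_o)\cong\mathbb Z[h^{\pm1}]$ lies in homological degree $0$, as it does for $M=C(L)$. Fix a homogeneous generator $\alpha$. A homogeneous class $\xi\in H^0(M)$ maps to $\lambda(\xi)h^j\alpha$ for some $j$ and an integer $\lambda(\xi)$. Local morphisms preserve $\lambda$ up to sign. The same definitions apply over a field.

Finally, $X\mapsto h-X$ induces, with suitable signs, a graded chain involution $\iota$ of $C(L)$ [Sch, §2]. It satisfies
$$\iota x_v=(h-x_v)\iota,\qquad \iota\equiv\pm\mathrm{id}\pmod h\ \text{ in each quantum degree}. \tag{5}$$
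For a knot $K$ and a field $F$ of characteristic $c$, the number $s_c(K)+1$ is the largest quantum degree of a class in $H^0(K;F)$ that is not $h$-torsion. Since $\iota$ exchanges the two Lee generators up to units,
$$s_c(K)+1=\max\{q(\xi):\xi\in H^0(K;F)\text{ homogeneous},\ \lambda(\xi)\neq0\}. \tag{6}$$

## 3. Highly twisted bands

For $e=(v,w)$, let
$$P_e=\big[\cdots\xrightarrow{V_e}R\{-6\}\xrightarrow{U_e}R\{-4\}\xrightarrow{V_e}R\{-2\}\xrightarrow{U_e}R\big],$$
with the last term in homological degree $0$. This is a graded-commutative dg algebra. It has an exterior generator $\theta_e$ of bidegree $(-1,-2)$ and a divided power generator $u_e$ of bidegree $(-2,-4)$, with
$$d\theta_e=U_e,\qquad du_e^{(k)}=V_e\theta_eu_e^{(k-1)}.$$
For a set $\mathcal E$ of pairs, put $P_{\mathcal E}=\bigotimes_{e\in\mathcal E}P_e$. Tensor products and Homs of $R$-modules are over $R$ unless indicated.

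**Lemma 3.1.** *Suppose $p_v$ and $p_w$ lie on different components of $L$, and let $e=(v,w)$. There are marked links $L^-$ and $L^+$, each obtained by joining these components by an oriented band, and morphisms in $\mathcal D(R)$*
$$C(L)\otimes P_e\{-1\}\to C(L^-),\qquad C(L^+)\to\operatorname{Hom}(P_e,C(L))\{1\}.$$
*The cone of the first has homology only in degrees $<-10$. The cone of the second has homology only in degrees $>10$.*

*Proof.* By Lemma 2.1 we may assume that $p_v$ and $p_w$ lie on adjacent antiparallel arcs, forming a tangle $T_0$. Then
$$U_e=\pm(X_{p_v}-X_{p_w}),\qquad V_e=\pm(X_{p_v}+X_{p_w}-h).$$
Let $T_\infty$ be the other crossingless tangle, obtained by attaching an untwisted band.

Attach instead a band with $2a$ half twists, all crossings being negative. By the standard calculation for a two-strand twist, its complex is homotopy equivalent to
$$T_\infty\xrightarrow{\text{saddle}}T_0\xrightarrow{U_e}T_0\xrightarrow{V_e}\cdots\xrightarrow{V_e}T_0\xrightarrow{U_e}T_0\{-1\}.$$
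Here $T_\infty$ is in degree $-2a$, the last term is in degree $0$, and the other quantum shifts are determined by homogeneity.

Map $T_0\otimes P_e\{-1\}$ to this complex by the identity in degrees $>-2a$, and by a suitably signed saddle in degree $-2a$. This is a chain map, because a saddle kills $U_e$ and the composite of the two saddles is $\pm V_e$. Now glue in the rest of the diagram. If that has $r$ crossings, the cone has homology only in degrees $\le r-2a$. Take $a$ large.

For $L^+$, use positive crossings and the dual tangle map. ∎

## 4. The cube link

Let $I=\{0,1\}^3$ and $\epsilon_v=(-1)^{v_1+v_2+v_3}$. Draw the edge graph $\Gamma$ of the cube in a disc, with the face $v_2=1$ as the outer square. Consider braids on these eight points, with the strand at $v$ oriented up or down according to $\epsilon_v$.

Each of the five bounded faces $\phi$ has a disc neighbourhood $D_\phi$ containing exactly its four vertices. Let $\Omega_\phi$ be the left-handed full twist on the four strands in $D_\phi$. Define
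$$\beta=\big(\Omega_{v_3=0}^k\,\Omega_{v_3=1}^k\big)\cdot\Omega_{v_2=0}^k\cdot\big(\Omega_{v_1=0}^k\,\Omega_{v_1=1}^k\big),$$
read from bottom to top. We call the three factors *layers*. The discs within one layer are disjoint. The *cube link* $L_\square$ is the closure of the pure braid $\beta$, marked on its eight closing strands.

Define quotient rings of $R$ by
$$A_j=R/(x_v-x_w:v_j=w_j)\quad(j=1,2,3),\qquad A=R/(x_v-x_w:\text{all }v,w).$$
Let $\pi:A_j\to A$ be the projections. Define $B_\square$ by the exact sequence
$$0\to B_\square\to A_1\oplus A_2\oplus A_3\xrightarrow{(\pi a_1-\pi a_2,\ \pi a_2-\pi a_3)}A\oplus A\to0. \tag{7}$$

Put $x=x_{000}$, $y_1=x_{100}-x$, $y_2=x_{010}-x$ and $y_3=x_{001}-x$. The kernel of $A_j\to A$ has $\Lambda$-basis $y_j,xy_j$, and $y_j$ vanishes in $A_i$ for $i\ne j$. Hence $B_\square$ is a quotient ring of $R$, with $\Lambda$-basis
$$1,\ x,\ y_j,\ xy_j\qquad(j=1,2,3). \tag{8}$$
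In this ring, $x_v=x+v_1y_1+v_2y_2+v_3y_3$.

**Theorem 4.1.** *For large $k$ there are grading-preserving local morphisms in $\mathcal D(R)$*
$$B_\square\{8\}\longrightarrow C(L_\square)\longrightarrow B_\square\{8\}.$$

### The full twist on four strands

Let $\Omega$ be the left-handed full twist on four alternately oriented strands. Every crossingless tangle with the same endpoints admits a compatible orientation.

**Lemma 4.2.**

(a) *The complex $[\![\Omega^k]\!]$ is homotopy equivalent to a complex of crossingless tangles in degrees $\geq0$, in which every term with a through strand has degree $\ge 2k-2$.*

(b) *There is a grading-preserving chain map $[\![\mathbf 1]\!]\to[\![\Omega]\!]$ from the identity braid. It induces a local map whenever $\Omega$ is inserted into a marked link diagram away from the marked points.*

*Proof.* Let $Y_i=\sigma_i^{-1}\sigma_{i+1}^{-1}\sigma_i^{-1}$. Then $Y_1Y_2=(\sigma_1^{-1}\sigma_2^{-1}\sigma_3^{-1})^2$, so $\Omega=(Y_1Y_2)^2$.

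With alternating orientations, the three-strand half twist $Y$ has two positive crossings and one negative crossing. Write $e_1,e_2$ for the Temperley–Lieb generators. In the cube of resolutions, deloop $e_1e_1$. Cancel one summand against $e_1e_2e_1=e_1$, and the other against a copy of $e_1$ in the next degree. This gives the familiar complex
$$[\![Y]\!]\simeq\Big[(e_1e_2\oplus e_2e_1)\{1\}\xrightarrow{\left(\begin{smallmatrix}z&z\\ z&z\end{smallmatrix}\right)}(e_1\oplus e_2)\{2\}\xrightarrow{(z\ \ -z)}\mathbf 1\{3\}\Big] \tag{9}$$
in degrees $0,1,2$. Each $z$ denotes a saddle.

(a) By (9), $[\![\Omega]\!]$ has a model in degrees $\ge0$ in which the identity tangle occurs only in degree $8$.

If a crossingless tangle $t$ has no through strands, then $\Omega t$ is isotopic to $t$. If it has two, then $\Omega t$ is isotopic to $t$ with a left-handed full twist on those strands. They are antiparallel, so this twist has a complex in degrees $0,1,2$, with through strands only in degree $2$.

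Stack $\Omega$ onto each term of a model for $\Omega^{k-1}$ and substitute these equivalences. By induction we obtain a model for $\Omega^k$ whose terms with $0$, $2$ and $4$ through strands have degrees at least $0$, $2k-2$ and $8k$ respectively.

(b) Enlarge Bar-Natan's category to allow abstract oriented $1$-manifolds with the given boundary, and abstract oriented dotted cobordisms, with the same local relations. Planar objects and cobordisms are oriented by checkerboard colouring. In both categories, a morphism space has a basis consisting of unions of discs with at most one dot each. So the planar category embeds fully faithfully, compatibly with stacking.

Let $w$ be the abstract three-strand tangle given by the permutation $(13)$. There is a single oriented saddle from $w$ to each of $e_1e_2$ and $e_2e_1$. For $i=1,2$, the two resulting composites $w\to e_i$ agree, because each is a disc. Hence $(z,-z)$ defines a grading-preserving chain map $w\to[\![Y]\!]$.

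Invert $h$ and pass to the summand on which all boundary dots equal $0$, or to the one on which they all equal $h$. Every saddle above becomes invertible, since its composite with the reverse saddle is $\mp h$. It follows from (9) that $w\to[\![Y]\!]$ is a homotopy equivalence on these summands.

Stack four such maps. Since $((13)(24))^2=1$, we obtain a map $[\![\mathbf1]\!]\to[\![\Omega]\!]$, which lies in the planar category by fullness. It is again an equivalence on the two summands: dots slide along strands up to homotopy, so summands with other dot values at intermediate levels are contractible.

In a link diagram, the alternating orientation makes the colour on the left the same at all eight endpoints. So one of these two summands contains $\alpha_\emptyset$, and the map is local. ∎

### The first morphism of Theorem 4.1

Identify each $D_\phi$ with a standard four-pointed disc, ordering the points around the face. The two crossingless ways to cap off these points then correspond to the two perfect matchings of $\phi$ by its edges. We obtain a diagram of $L_\square$ with five boxes containing $\Omega^k$. The number $r$ of crossings outside the boxes is independent of $k$.

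We use the following observation.

> $(*)$ Let $m,m'$ be perfect matchings of $\Gamma$. The link formed by cups along $m$ followed by caps along $m'$ is an unlink. Its components are the cycles of $m\cup m'$, where a common edge counts as a cycle.

Indeed, a common edge gives a small split circle, and the other components project to disjoint embedded cycles in the plane.

**Claim.** *Filling all five boxes with crossingless tangles without through strands gives an unlink.*

The bottom and top layers each cut all eight strands. So, apart from small circles inside the boxes, the filled link is a split union of two pieces. The piece containing the closing strands is an unlink by $(*)$.

The other piece has a lower half, consisting of cups along a perfect matching of $\Gamma$ and caps along a matching of the inner square. The union of these two matchings consists of disjoint paths and cycles, and the paths end at the four outer vertices. So the lower half can be flattened into a horizontal copy of the region $Z$ bounded by the outer square. The same holds for the upper half. The halves are joined by the four vertical strands at the corners of $Z$. Thus this piece can be isotoped into the sphere $\partial(Z\times[0,1])$, and it is an unlink. This proves the claim.

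Now substitute the model of Lemma 4.2(a) into each box. The resulting complex is filtered by complexes of filled diagrams, each shifted up in homological degree by some $d\geq0$. These diagrams inherit the orientation outside the boxes, so there is no further homological shift.

If no box has through strands, the claim shows that the Khovanov homology of the piece lies in degree $d$. Otherwise $d\geq2k-2$, and the piece lies in degrees $\ge 2k-2-r$. Choose $k$ with $2k-2\geq r$. Then
$$Kh^i(L_\square;\mathbb Z)=0\qquad(i<0).$$
The long exact sequence for multiplication by $h$ shows that $h$ is injective on $H^0(L_\square)$ and surjective on $H^i(L_\square)$ for $i<0$. Quantum degrees are bounded above, so $H^i(L_\square)=0$ for $i<0$. Truncation therefore gives a morphism
$$H^0(L_\square)\to C(L_\square)$$
in $\mathcal D(R)$ that induces the identity on $H^0$.

For a sublink $J$, regarded as a subset of $I$,
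$$\operatorname{lk}(J,L_\square\setminus J)=k\sum_\phi\Big(\sum_{v\in J\cap\phi}\epsilon_v\Big)^2,$$
where $\phi$ runs over the five bounded faces. If this is zero, the indicator function of $J$ has zero alternating sum on these faces. That forces the coefficients of $v_1v_2$, $v_1v_3$, $v_2v_3$ and $v_1v_2v_3$ in its multilinear expansion to vanish. So the indicator function is one of $0,1,v_j,1-v_j$, and the action of $R$ on $\alpha_J$ factors through some $A_j$.

It follows that $\ker(R\to B_\square)$ annihilates $h^{-1}H^0(L_\square)$, and hence $H^0(L_\square)$.

Finally, apply Lemma 4.2(b) to each of the $5k$ twists. This gives a local map from the complex of the eight-component unlink to $C(L_\square)$. The image $\xi$ of $1^{\otimes8}$ has $q(\xi)=8$ and $\lambda(\xi)=\pm1$. Sending $1$ to $\xi$ defines the required local morphism
$$B_\square\{8\}\to H^0(L_\square)\to C(L_\square).$$

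### The second morphism of Theorem 4.1

Let $m_j$ be the perfect matching of $\Gamma$ by edges in direction $j$. We use two further matchings:

- $a$ agrees with $m_1$ on the face $v_3=0$ and with $m_2$ on the face $v_3=1$;
- $b$ agrees with $m_3$ on the face $v_1=0$ and with $m_2$ on the face $v_1=1$.

Let $T(m,m')$ be the tangle whose bottom endpoints are joined along $m$ and whose top endpoints are joined along $m'$. Changing a matching on one bounded face is an oriented saddle. So we have saddles
$$T(m_2,m_3)\to T(a,m_3)\leftarrow T(m_1,m_3)\to T(m_1,b)\leftarrow T(m_1,m_2).$$
Call these tangles $T_1,T_{12},T_2,T_{23},T_3$, in order.

For $T_j$, the union of the two matchings consists of the squares $v_j=0$ and $v_j=1$. For $T_{12}$ and $T_{23}$ it is a single eight-cycle. By $(*)$ and Lemma 2.1, the closures of these tangles have complexes $A_j\{2\}$ and $A\{1\}$ respectively. The saddle maps between them are local and $R$-linear of degree $-1$, so they equal $\pm\pi$.

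For each of the five pairs $(m,m')$, consider the plat closure of $\beta$, with cups along $m$ below and caps along $m'$ above. Cups or caps that match the vertices of $\phi$ among themselves absorb $\Omega_\phi$ by an isotopy. In all five cases, $m$ absorbs the bottom layer and $m'$ absorbs the top layer. Also $m=m_1$ or $m'=m_3$, and either of these then absorbs the middle layer.

By $(*)$, therefore, $\overline\beta\cup T_j$ is a two-component unlink, while $\overline\beta\cup T_{12}$ and $\overline\beta\cup T_{23}$ are unknots.

Two discs bounded by $\overline\beta\cup T_j$ form an oriented tangle cobordism from $\beta$ to $T_j$. It induces a map
$$g_j:[\![\beta]\!]\to[\![T_j]\!]$$
of quantum degree $2-8=-6$, which is local on closures.

By (2), the group of homotopy classes of maps $[\![\beta]\!]\to[\![T_{12}]\!]$ of bidegree $(0,-7)$ is $H^{0,1}(\text{unknot})=\mathbb Z$. The composites of $g_1$ and $g_2$ with the saddles lie in this group. Both are local on closures, so both are generators. Hence they agree up to sign. The same argument applies to $g_2$, $g_3$ and $T_{23}$.

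After taking closures and changing the signs of $g_1$ and $g_3$ if necessary, we have local morphisms $g_j:C(L_\square)\to A_j\{8\}$ with
$$\pi g_1=\pi g_2=\pi g_3\quad\text{in }\mathcal D(R).$$
By the exact triangle associated with (7), they lift to a morphism $C(L_\square)\to B_\square\{8\}$. It is local, because $g_1$ and $B_\square\to A_1$ are local. This proves Theorem 4.1. ∎

## 5. Band sums of cube links

Let $L$ be the split union of $n$ cube links. From now on $I$ is the set of its $8n$ components, and $R$ is the corresponding ring. Let $B$ be the tensor product over $\Lambda$ of $n$ copies of $B_\square$. Taking tensor products in Theorem 4.1 gives local morphisms
$$B\{8n\}\to C(L)\to B\{8n\}. \tag{10}$$

Choose a tree with vertex set $I$, orient its edges, and partition them into sets $\mathcal E$ and $\mathcal F$. Using Lemma 3.1, first attach a negative band for each edge of $\mathcal E$, obtaining a link $L'$. Then attach a positive band for each edge of $\mathcal F$, obtaining a knot $K$. We retain all marked points throughout.

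Tensoring with $P_e$ preserves upper bounds on the degrees of homology, and $\operatorname{Hom}(P_e,-)$ preserves lower bounds. So we obtain morphisms
$$C(L)\otimes P_{\mathcal E}\{-|\mathcal E|\}\to C(L'),\qquad C(K)\to\operatorname{Hom}(P_{\mathcal F},C(L'))\{|\mathcal F|\}, \tag{11}$$
whose cones have homology only in degrees $<-10$ and $>10$ respectively.

Since $U_e=0$ and $V_e=-h$ in $R_o$, the inclusion $R\to P_e$ is local. It follows that the maps (11) are local, as is evaluation at $1\in P_{\mathcal F}$.

Put
$$N=B\otimes P_{\mathcal E},\qquad q_0=8n-|\mathcal E|+|\mathcal F|.$$
On $N^0=B$, the coefficient $\lambda$ is evaluation at $x_v=0$, $h=1$.

Let $\Bbbk$ be $\mathbb Z$ or a field, and take coefficients in $\Bbbk$. All complexes in (10) and (11) are free over $\Lambda$. Changing coefficients and reducing modulo $h$ alter the bounds on the cones by at most two.

**Lemma 5.1.**

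(a) *A chain map $\psi:P_{\mathcal F}\to N$ of quantum degree $j$ determines a class $[\psi]\in H^{0,q_0+j}(K;\Bbbk)$ with $\lambda([\psi])=\pm\lambda(\psi(1))$. This assignment is $R$-linear and compatible with change of coefficients. If $\psi$ is null-homotopic modulo $h$, then $[\psi]$ maps to zero in $Kh^0(K;\Bbbk)$.*

(b) *For each $\xi\in H^{0,q_0+j}(K;\Bbbk)$ there is a chain map $\psi:P_{\mathcal F}^{\geq-2}\to N$ of quantum degree $j$ with $\lambda(\psi(1))=\pm\lambda(\xi)$. Here $P_{\mathcal F}^{\ge-2}$ is the subcomplex of terms in degrees $-2,-1,0$.*

*Proof.* The second map in (11) identifies $H^0(K;\Bbbk)$ with the homotopy classes of chain maps $P_{\mathcal F}\to C(L')$. The same holds modulo $h$.

For (a), compose $\psi$ with the morphisms $N\to C(L)\otimes P_{\mathcal E}\to C(L')$, suppressing quantum shifts.

For (b), restrict the chain map representing $\xi$ to $P_{\mathcal F}^{\geq-2}$. This is a complex of free modules in degrees $\geq-2$, so it has no nonzero morphism to the cone of the first map in (11). Hence the restriction lifts to $C(L)\otimes P_{\mathcal E}$. Compose the lift with the second map in (10), tensored with $P_{\mathcal E}$. The result is represented by a chain map, because its source is bounded and free. ∎

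### Reduction to linear algebra

Let $S$ be the polynomial ring over $\Bbbk[h]$ with four variables $x,y_1,y_2,y_3$ for each cube. Define $x_v=x+\sum_jv_jy_j\in S$, using the variables of the cube containing $v$. By (8), the map $S\to B$ is an isomorphism on constants and on linear forms, counting $h$ as a linear form.

Define a linear map
$$Q:\Bbbk^I\to S,\qquad Q([v])=x_v^2-hx_v,$$
and let $W_\Bbbk=\ker Q$. For $e=(v,w)$ put $\partial e=[v]-[w]$, so that $Q(\partial e)=U_eV_e$ by (3).

The module $W_\Bbbk$ is a direct sum over the cubes. For a vector $\sum c_v[v]$ on one cube, put $M_T=\sum_vc_v\prod_{j\in T}v_j$ for $T\subset\{1,2,3\}$. These eight functionals form a coordinate system, and
$$Q\Big(\sum c_v[v]\Big)=M_\emptyset(x^2-hx)+\sum_jM_j\,(y_j^2+2xy_j-hy_j)+2\sum_{i<j}M_{ij}\,y_iy_j.$$
So the kernel is given by $M_\emptyset=M_j=2M_{ij}=0$. This has two consequences.

- **(W1)** If $2\ne0$ in $\Bbbk$, then $W_\Bbbk$ is spanned by the vectors $\sum_v\epsilon_v[v]$, one for each cube.
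- **(W2)** If $2=0$ in $\Bbbk$, then $W_\Bbbk$ contains the sum of the four vertices of any face.

Let $\Bbbk^I_0$ be the module of vectors with coordinate sum zero, and define
$$G_\Bbbk(\mathcal E)=\Bbbk^I_0\big/\big(W_\Bbbk+\langle\partial e:e\in\mathcal E\rangle\big).$$
It is generated by the $\partial f$ with $f\in\mathcal F$, because $\mathcal E\cup\mathcal F$ is a spanning tree.

**Proposition 5.2.** *Let $\xi\in H^0(K;\Bbbk)$ be homogeneous. If $q(\xi)>q_0$, then $\lambda(\xi)=0$. If $q(\xi)=q_0$, then $\lambda(\xi)$ annihilates $G_\Bbbk(\mathcal E)$.*

*Proof.* Take $\psi$ from Lemma 5.1(b). The ring $B$ vanishes in positive quantum degrees, which proves the first statement.

Suppose $q(\xi)=q_0$. Then $\psi(1)$ is a scalar $\ell=\pm\lambda(\xi)$. For $f\in\mathcal F$, the gradings force
$$\psi(\theta_f)=\sum_e a_e\theta_e,\qquad \psi(u_f)=\sum_e c_eu_e+\sum_{e,e'}b_{ee'}\theta_e\theta_{e'},$$
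with all coefficients in $\Bbbk$ and all sums over $\mathcal E$. The chain map equations are
$$\sum_e a_eU_e=\ell U_f,\qquad \sum_e c_eV_e\theta_e+\sum_{e,e'}b_{ee'}(U_e\theta_{e'}-U_{e'}\theta_e)=V_f\sum_e a_e\theta_e.$$
These are equalities between linear forms, so they hold over $S$ as well as over $B$. Substituting $U_e$ for $\theta_e$ in the second gives
$$\sum_e c_eU_eV_e=\ell\,U_fV_f\quad\text{in }S.$$
Thus $\ell\,\partial f-\sum c_e\partial e\in W_\Bbbk$. So $\ell$ annihilates every generator of $G_\Bbbk(\mathcal E)$. ∎

**Proposition 5.3.** *Let $\mathcal E'$ be a set of pairs with $G_\Bbbk(\mathcal E')=0$. For every pair $f$ there is a grading-preserving unital map of dg $R$-algebras $P_f\to B\otimes P_{\mathcal E'}$. Consequently there is also such a map $P_{\mathcal F}\to B\otimes P_{\mathcal E'}$.*

*Proof.* By hypothesis there are $c_e\in\Bbbk$ with
$$U_fV_f=\sum_{e\in\mathcal E'}c_eU_eV_e\quad\text{in }S.$$
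Comparing coefficients of $h$ gives $U_f=\sum c_eU_e$. This applies to every pair $f$, so the $U_e$ with $e\in\mathcal E'$ span the $\Bbbk$-module $D$ generated by all differences $x_v-x_w$. The module $D$ is a direct summand of the linear forms in $S$, so $\operatorname{Sym}^2D$ embeds in $S$.

Let $\Theta$ be the free $\Bbbk$-module on the $\theta_e$. The surjection $\Theta\to D$, $\theta_e\mapsto U_e$, gives an exact sequence of $\Bbbk$-modules
$$\textstyle\bigwedge^2\Theta\xrightarrow{\ d\ }D\otimes_\Bbbk\Theta\to\operatorname{Sym}^2D\to0.$$
Indeed, the cokernel of $d$ is the quotient of $\operatorname{Sym}^2\Theta$ by $\ker(\Theta\to D)\cdot\Theta$.

The element $\sum c_e(V_f-V_e)\theta_e$ lies in $D\otimes_\Bbbk\Theta$, and its image in $\operatorname{Sym}^2D$ is zero. So it equals $d\omega$ for some $\omega\in\bigwedge^2\Theta$. Set
$$\theta=\sum c_e\theta_e,\qquad u=\sum c_eu_e+\omega.$$
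Then $d\theta=U_f$ and $du=V_f\theta$.

The element $u$ has divided powers. They are computed from the sum formula, together with $(\theta_e\theta_{e'})^{(k)}=0$ for $k\geq2$, and they satisfy $du^{(k)}=(du)u^{(k-1)}$. Hence $\theta_f\mapsto\theta$ and $u_f^{(k)}\mapsto u^{(k)}$ define the required map. Multiplying these maps over $f\in\mathcal F$ proves the last assertion. ∎

**Proposition 5.4.** *Suppose $G_{\mathbb Z}(\mathcal E)$ is generated by $\partial f$ for a single $f\in\mathcal F$.*

(a) *For a field $F$ of characteristic $c$, we have $s_c(K)=q_0-1$ if $G_F(\mathcal E)=0$, and $s_c(K)=q_0-3$ otherwise.*

(b) *If $G_{\mathbb Z}(\mathcal E)$ has finite order $m$, then $Kh^{0,q_0-4}(K;\mathbb Z)$ contains an element of order $m$.*

*Proof.* We have $G_{\mathbb Z}(\mathcal E\cup\{f\})=0$. So Proposition 5.3 gives a unital chain map $\psi:P_{\mathcal F}\to N\otimes P_f$ over $\mathbb Z$.

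Let $\mu:P_f\to R$ be multiplication by $V_f$ in degree $0$, and zero in other degrees. It is a chain map, since $U_fV_f=0$. By Lemma 5.1(a), the class
$$\gamma=[(1\otimes\mu)\psi]\in H^0(K;\mathbb Z)$$
has $q(\gamma)=q_0-2$ and $\lambda(\gamma)=\pm1$.

(a) By (6), the class $\gamma$ shows that $s_c(K)\ge q_0-3$. Proposition 5.2 shows that $s_c(K)\leq q_0-1$, with strict inequality if $G_F(\mathcal E)\neq0$. If $G_F(\mathcal E)=0$, then Proposition 5.3 and Lemma 5.1(a) give a class of degree $q_0$ with $\lambda=\pm1$. Since $s_c(K)$ is even and $q_0$ is odd, (a) follows.

(b) Write $f=(v,w)$. Put $\zeta=(h-x_v)\gamma$, and let $\bar\zeta$ be its image in $Kh^{0,q_0-4}(K;\mathbb Z)$.

*The class $\bar\zeta$ has finite order.* Since $G_{\mathbb Q}(\mathcal E)=0$, there is a unital chain map $\rho:P_f\to N$ over $\mathbb Q$. Let $b_i$ be the standard generator of $P_f$ in degree $-i$, and define an $R$-linear map by
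$$\kappa(b_i)=-x_v\,\rho(b_{i+1}).$$
Modulo $h$ we have $x_v(U_f+V_f)=0$. Therefore, modulo $h$,
$$(d\kappa+\kappa d)(b_0)=x_vV_f,\qquad (d\kappa+\kappa d)(b_i)=0\quad(i\geq1).$$
So $x_v\mu$, regarded as a map $P_f\to N$, is null-homotopic modulo $h$. The same then holds for its $N$-linear extension $1\otimes x_v\mu:N\otimes P_f\to N$. By Lemma 5.1(a), $\bar\zeta$ vanishes in $Kh(K;\mathbb Q)$.

*Its order is divisible by $m$.* Suppose $j\bar\zeta=0$. Then $j\zeta=h\xi$ for some $\xi\in H^{0,q_0-2}(K;\mathbb Z)$, and $\lambda(\xi)=\pm j$.

By (5), $h\,\iota\xi=jx_v\,\iota\gamma$, so $\lambda(\iota\xi)=0$. Again by (5), for one choice of sign we can write $\xi\pm\iota\xi=h\xi'$. Then $q(\xi')=q_0$ and $\lambda(\xi')=\pm j$. Proposition 5.2 gives $m\mid j$.

A suitable multiple of $\bar\zeta$ therefore has order exactly $m$. ∎

## 6. Proofs of the theorems

Given a partition of $I$ into classes, choose $\mathcal E$ to consist of a spanning tree on each class. Then $\Bbbk^I/\langle\partial e:e\in\mathcal E\rangle$ is free, with one generator $t_i$ for each class.

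**Proof of Theorems A and C.** Take $n$ cubes, indexed by $i\in\mathbb Z/n$, and form $n$ classes, also indexed by $\mathbb Z/n$. In cube $i$:

- put the vertex $000$ in class $i+1$;
- put the vertex $110$ in class $i-1$;
- put the other six vertices in class $i$.

Let $\mathcal F$ consist of one edge from class $i+1$ to class $i$ for each $0\le i\le n-2$. Call the resulting knot $K_n$. We have $|\mathcal E|=7n$ and $|\mathcal F|=n-1$, so $q_0=2n-1$.

The vector $\sum\epsilon_v[v]$ of cube $i$ maps to
$$t_{i+1}-2t_i+t_{i-1}.$$
The module of vectors with coordinate sum zero is generated by the elements $\delta_i=t_{i+1}-t_i$, with the single relation $\sum_i\delta_i=0$. The cubes impose the relations $\delta_i=\delta_{i-1}$. By (W1),
$$G_{\mathbb Z}(\mathcal E)=\mathbb Z/n,\qquad G_F(\mathcal E)=F/nF\quad\text{if }\operatorname{char}F\neq2.$$
Each edge of $\mathcal F$ gives a generator.

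In characteristic $2$, the face $v_1=0$ of cube $i$ maps to $t_{i+1}+3t_i=\delta_i$. So $G_F(\mathcal E)=0$ by (W2). Proposition 5.4 now gives the stated values of $s_c(K_n)$, and it gives Theorem C.

For $K_*$, take one cube and two classes: the set $\{000,100\}$ and its complement. Then $|\mathcal E|=6$, $|\mathcal F|=1$ and $q_0=3$. The vector $\sum\epsilon_v[v]$ maps to zero. So $G_\Bbbk(\mathcal E)=\Bbbk$ when $2\neq0$ in $\Bbbk$, generated by the one edge of $\mathcal F$. In characteristic $2$, the face $v_1=0$ kills this generator. Proposition 5.4(a) gives $s_2(K_*)=2$ and $s_c(K_*)=0$ for $c\ne2$. ∎

**Proof of Theorem B.** Necessity is Schütz's result quoted in the introduction [Sch, §4].

For sufficiency, recall that each $s_c$ is a homomorphism and takes the value $2$ on the positive trefoil. By Theorem A, suitable sums of $-K_p$ (for odd $p$) or $K_*$ (for $p=2$) with trefoils realize the sequence that is $2$ in position $p$ and $0$ elsewhere. Together with the trefoil, these generate all the stated sequences. By (1), adding copies of $\pm9_{42}$ adjusts $q_M$ to any integer without changing any $s_c$.

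Let $K$ be the knot so obtained. Borodzik and Feller [BF] proved that every knot is topologically concordant to a strongly quasipositive knot. Let $K'$ be such a knot for $K$, and let $g$ be its genus. Every slice-torus invariant of a strongly quasipositive knot equals its genus [Li].

Let $K''$ be the untwisted positive Whitehead double of the positive trefoil. It is strongly quasipositive of genus one. It has Alexander polynomial $1$, so it is topologically slice by Freedman's theorem. Then
$$K\ \#\ (-K')\ \#\ gK''$$
is topologically slice, and every slice-torus invariant takes the same value on it as on $K$. ∎
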